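\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\1{{\bf 1}}
\def\sA{{\mathcal A}}
\def\sF{{\mathcal F}}
\def\eps{\varepsilon}

\begin{document}

\title{\Large\bf Critical Behavior of Long-range Self-avoiding Walk at and below the Upper Critical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study strictly self-avoiding walk on $\Z^d$ with step weights comparable to $|x|^{-d-\alpha}$, $0<\alpha<1$, by means of a uniform boundary Harnack principle. Without any small parameter, we prove that the critical two-point function decays like $|x|^{\alpha-d}$ and that the susceptibility has mean-field behavior if and only if $d>2\alpha$, as predicted by Fisher, Ma and Nickel. We also construct the infinite self-avoiding walk.
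\end{abstract}

\section{Introduction}

Self-avoiding walk is the standard model of a linear polymer, and its critical behavior in low dimensions is one of the oldest open problems of probability theory; see \cite{MS}.

In 1972 Fisher, Ma and Nickel \cite{FMN} predicted the critical behavior of $O(n)$ models whose interaction decays like $|x|^{-d-\alpha}$. Self-avoiding walk with long steps is the case $n=0$. The predictions are expected to hold for $\alpha$ below a crossover value \cite{Sak}, which equals $1$ when $d=1$. The first is that the critical two-point function decays like $|x|^{\alpha-d}$, even where the model is not mean-field. The second is that the upper critical dimension is $2\alpha$: the susceptibility diverges with exponent $1$ if $d>2\alpha$, has a logarithmic correction if $d=2\alpha$, and diverges with a larger exponent if $d<2\alpha$.

All the proofs for self-avoiding walk that we know of need a small parameter. Above the critical dimension, Heydenreich, van der Hofstad and Sakai \cite{HHS} proved mean-field behavior for sufficiently spread-out steps, and Chen and Sakai \cite{CS} found the asymptotics of the two-point function for such steps. Below the critical dimension, Slade \cite{Sl} and Lohmann, Slade and Wallace \cite{LSW} confirmed the predictions for the susceptibility and the two-point function by a renormalization group method. They require the walk to be only weakly self-avoiding and $2\alpha-d$ to be small. A related problem is to construct the infinite self-avoiding walk. For nearest-neighbor steps this has been done in high dimensions \cite{La, HS} and in half-spaces \cite{LSchW}. We know of no construction in the whole lattice for a strictly self-avoiding walk whose exponents are neither mean-field nor ballistic.

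More is known for long-range percolation. For $\alpha<1$ its critical two-point function was determined by Hutchcroft \cite{H1, H2} and B\"aumler and Berger \cite{BB}, and its low-dimensional regime was analyzed in \cite{H3}. These works use monotonicity and positive correlations, which self-avoiding walk lacks.

Here we prove both predictions and construct the infinite walk for the strictly self-avoiding model, for every $d\ge1$ and every $\alpha\in(0,1)$. For $d=1$ this is the entire predicted range, and it contains all three regimes. For $d\ge 2$ it lies in the mean-field regime, where we remove the spread-out assumption.

The main idea comes from the potential theory of jump processes. Kim, Song and Vondra\v{c}ek \cite{KSV}, extending Bogdan, Kulczycki and Kwa\'snicki \cite{BKK}, proved an approximate factorization of nonnegative harmonic functions that vanish locally outside an open set. Such a function is comparable to a mean exit time multiplied by a single tail integral, with constants that do not depend on the set. Given its past, a self-avoiding walk continues as a self-avoiding walk in a random set about which nothing is known. An estimate that is uniform over all sets is therefore exactly what one needs. We prove such a factorization for self-avoiding walk (Theorem \ref{t:bhp}), with a local susceptibility in place of the mean exit time.

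We now describe the model. Let $|x|$ be the maximum norm on $\Z^d$. Let $J:\Z^d\to[0,\infty)$ satisfy $J(0)=0$, $J(x)=J(-x)$, $\sum_xJ(x)=1$ and the following condition.

\medskip\noindent
{\bf (H):} For some $\alpha\in(0,1)$ and $\kappa\ge1$,
$$
\kappa^{-1}|x|^{-d-\alpha}\le J(x)\le\kappa|x|^{-d-\alpha},\qquad x\ne0 .
$$

A \emph{walk} is a sequence $\omega=(\omega_0,\dots,\omega_n)$, $n\ge0$, of \emph{distinct} points of $\Z^d$. Its weight at fugacity $z>0$ is
$$
w(\omega)=\prod_{i=1}^n zJ(\omega_i-\omega_{i-1}).
$$
The weight of a family of walks is the sum of the weights of its members. Let $z^nZ_n$ be the weight of the $n$-step walks from $0$. Since $Z_{n+m}\le Z_nZ_m$ and $J(e_1)^n\le Z_n\le 1$, the limit $z_c=\lim_n Z_n^{-1/n}\in[1,\infty)$ exists, and $Z_n\ge z_c^{-n}$. Thus the \emph{susceptibility} $\chi=\chi(z)=\sum_nz^nZ_n$ is finite exactly when $z<z_c$, and
\begin{equation}\label{e:mf}
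\chi(z)\ge(1-z/z_c)^{-1},\qquad z<z_c .
\end{equation}
For $D\subset\Z^d$ let $G_D(x,y)$ be the weight of the walks from $x$ to $y$ that lie in $D$. The \emph{two-point function} is $G=G_{\Z^d}$.

\begin{thm}\label{t:two}
Assume {\bf (H)}. Uniformly in $z\in[z_c/2,z_c]$ and $x\ne0$,
$$
G(0,x)\asymp |x|^{\alpha-d}\wedge\frac{\chi(z)^2}{|x|^{d+\alpha}} .
$$
In particular, $G(0,x)\asymp|x|^{\alpha-d}$ at $z=z_c$.
\end{thm}

Accordingly we call $\xi=\chi^{1/\alpha}\in[1,\infty]$ the correlation length. For $z<z_c$ the renormalized coupling constant is
$$
g_{\rm ren}(z)=\frac1{\chi^2\xi^d}\sum_{\omega,\omega':\ \omega_0=0,\ \omega\cap\omega'\ne\emptyset}w(\omega)w(\omega').
$$
Hyperscaling is the statement that $g_{\rm ren}$ stays bounded away from $0$ and $\infty$, so that the interaction survives at large scales.

\begin{thm}\label{t:chi}
Assume {\bf (H)}. There are constants $c,C,\delta>0$ such that the following hold for $\eps=1-z/z_c\in(0,1/2]$.
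\begin{itemize}
\item[(i)] If $d>2\alpha$, then $\eps^{-1}\le\chi(z)\le C\eps^{-1}$.
\item[(ii)] If $d=1$ and $\alpha=1/2$, then
$c\,\eps^{-1}|\log\eps|^{\delta}\le\chi(z)\le C\eps^{-1}|\log\eps|$.
\item[(iii)] If $d=1$ and $1/2<\alpha<1$, then
$$
c\,\eps^{-1-\delta}\le\chi(z)\le C\eps^{-\alpha/(1-\alpha)}\qquad\text{and}\qquad c\le g_{\rm ren}(z)\le C .
$$
\end{itemize}
\end{thm}

For $z\le z_c$ and $x,y\in D$, let $\P^D_{x,y}$ be the probability measure proportional to $w$ on the walks from $x$ to $y$ in $D$. For $z<z_c$, let $\P_z$ be the probability measure proportional to $w$ on all walks from $0$. We write $[\eta]$ for the event that the walk begins with $\eta$.

\begin{thm}\label{t:inf}
Assume {\bf (H)}. There is a probability measure $\P_\infty$ on infinite self-avoiding walks from $0$ such that, for every walk $\eta$ from $0$,
$$
\P_\infty([\eta])=\lim_{z\uparrow z_c}\P_z([\eta])=\lim\P^D_{0,y}([\eta]).
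$$
In the last limit $z\to z_c$ with $z\le z_c$, $|y|\to\infty$ with $y\in D$, and ${\rm dist}(0,D^c)\to\infty$, in an arbitrary manner. The choices $z=z_c$ and $D=\Z^d$ are allowed.
\end{thm}

The strong Markov property, Dynkin's formula and the Harnack inequality used in \cite{KSV} are not available here. What we take from \cite[Section 5]{KSV} is the form of the factorization, the averaging of exit kernels over the radius, and the lower bound by a single jump. Sections 2 and 3 estimate the local susceptibility and prove Theorem \ref{t:two}. They use inequalities of Simon--Lieb type \cite{Si, Li} and run parallel to the percolation arguments of \cite{BB, H1, H2}. Section 4 contains the factorization. In Section 5 we apply it at many scales and prove Theorem \ref{t:inf}; decoupling at a good scale is an idea familiar from Kesten's incipient infinite cluster \cite{Ke}. Theorem \ref{t:chi} is proved in Section 6, and Section 7 records what remains open.

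From now on {\bf (H)} holds and $z\in[z_c/2,z_c]$. The positive constants $c,C$ may change from line to line, while constants with subscripts are fixed. All of them depend only on $d$ and $J$, and never on $z$ or on the set $D$. We write $f\asymp g$ if $cg\le f\le Cg$.

\section{Preliminaries}

Let $B(x,r)=\{y\in\Z^d:|y-x|\le r\}$ and $B_r=B(0,r)$. Put
$$
\chi_D(x)=\sum_yG_D(x,y),\qquad \chi_r=\chi_{B_r}(0),\qquad m(r)=r^\alpha\wedge\chi .
$$
For a Markov chain, $\chi_D(x)$ would be the mean exit time from $D$.

Weights are invariant under translation and reversal. We obtain upper bounds by \emph{cutting} a walk into pieces and forgetting that the pieces avoid each other. We obtain lower bounds by \emph{joining} disjoint walks with single steps.

For $r\ge1$ define
$$
j_r(v)=(r+|v|)^{-d-\alpha},\qquad J_r(h)=zJ(h)\Big(1\wedge\frac{2|h|}r\Big).
$$
Then $\sum_vj_r(v)\le Cr^{-\alpha}$ and, with $c_0=z_c/(2\kappa)$,
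\begin{equation}\label{e:jump}
zJ(v-a)\ge c_0\,j_r(v),\qquad a\in B_r,\ v\notin B_r .
\end{equation}
The kernel $J_r$ comes from averaging over the radius. If $I=[r/2,r]$ or $I=[r,2r]$, then
\begin{equation}\label{e:avg}
\frac1{|I|}\int_I zJ(b-a)\1_{\{|a|\le s<|b|\}}\,ds\le J_r(b-a).
\end{equation}
Since $\alpha<1$, we have $\sum_{|h|\le\ell}|h|J(h)\le C\ell^{1-\alpha}$. Together with $\sum_{|h|>r}J(h)\le Cr^{-\alpha}$ this gives
\begin{equation}\label{e:sum1}
\sum_{|h|\le\ell}J_r(h)\le Cr^{-\alpha}\Big(1\wedge\frac\ell r\Big)^{1-\alpha},\qquad 1\le\ell\le\infty .
\end{equation}
Using \eqref{e:sum1} when $|b|\le4r$ and {\bf (H)} otherwise, we also get
\begin{equation}\label{e:sum2}
\sum_{a\in B_{2r}}J_r(b-a)\le Cr^dj_r(b),\qquad b\in\Z^d .
\end{equation}

\begin{lemma}\label{l:box}
For every $r\ge1$, $\chi_r\le Cr^\alpha$.
\end{lemma}

\begin{proof}
We may assume that $r$ is an integer. Since $\chi_r$ is a polynomial in $z$, we may also assume that $z<z_c$. The boxes $Q_k=B(5kre_1,2r)$, $k\ge0$, are disjoint. Let $S$ be the weight of all walks contained in $Q_0$. Considering the starting points in $B_r$, we see that $S\ge r^d\chi_r$.

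Choose one walk in each of $Q_0,\dots,Q_k$ and join them in this order. The joining steps have length at most $9r$, and different choices give different walks. Hence
$$
\sum_{k\ge0}S^{k+1}\big(c_0(9r)^{-d-\alpha}\big)^k\le|Q_0|\,\chi(z)<\infty .
$$
Therefore $S\le Cr^{d+\alpha}$.
\end{proof}

For $s\ge0$ and $\ell\in[1,\infty]$ let
$$
\varphi_\ell(s)=\sum_{a\in B_s,\ b\notin B_s,\ |b-a|\le\ell}G_{B_s}(0,a)\,zJ(b-a).
$$
Average this over $s\in[r/2,r]$, using $G_{B_s}\le G_{B_r}$, \eqref{e:avg} and \eqref{e:sum1}. We find that for every $r\ge1$ and every $\ell$,
\begin{equation}\label{e:phi}
\varphi_\ell(s)\le C_1\chi_r\,r^{-\alpha}\Big(1\wedge\frac\ell r\Big)^{1-\alpha}\qquad\text{for some }s\in[r/2,r].
\end{equation}
The \emph{$s$-exits} of a walk are the indices $\tau_1<\tau_2<\cdots$, where $\tau_0=0$ and $\tau_{k+1}$ is the first $i>\tau_k$ with $|\omega_i-\omega_{\tau_k}|>s$. By cutting at these indices, the walks from $0$ with all steps of length at most $\ell$ and exactly $k$ $s$-exits have weight at most
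\begin{equation}\label{e:SL}
\varphi_\ell(s)^k\chi_s .
\end{equation}

\begin{lemma}\label{l:trunc}
\begin{itemize}
\item[(a)] For $r\ge1$, $\chi_r\asymp m(r)$.
\item[(b)] For every $\theta\in(0,1)$ there is $K=K(\theta)\ge1$ such that for every $\ell\in[1,\infty)$ some $s\le K\ell$ satisfies $\varphi_\ell(s)\le\theta$.
\item[(c)] Let $\ell\in[1,\infty)$ and $t\in\mathbb R$. The walks from $0$ with all steps of length at most $\ell$ and with diameter at least $t$ have weight at most $Cm(\ell)e^{-ct/\ell}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The upper bound follows from Lemma \ref{l:box}. If $C_1\chi_rr^{-\alpha}>1/2$, the lower bound is clear. Otherwise \eqref{e:phi} and \eqref{e:SL} with $\ell=\infty$ give $\chi\le\sum_{k\ge0}2^{-k}\chi_r=2\chi_r$.

(b) Take $r=K\ell$ in \eqref{e:phi}. By Lemma \ref{l:box} the right side is at most $CK^{\alpha-1}$.

(c) Choose $s$ by (b) with $\theta=1/2$. A walk with steps of length at most $\ell$ and $k$ $s$-exits has diameter at most $k(s+\ell)+2s\le C(k+1)\ell$. Since $\chi_s\le Cm(\ell)$, the claim follows by summing \eqref{e:SL} over the $k\ge 0$ with $C(k+1)\ell\ge t$.
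\end{proof}

\section{Two-point Function Estimates}

The upper bound will be needed in the following stronger form.

\begin{lemma}\label{l:diam}
Let $a,b\in\Z^d$ and $t\ge1$. The walks from $a$ to $b$ with diameter at least $t$ have weight at most $Ct^{-d-\alpha}m(t)^2\le Ct^{\alpha-d}$.
\end{lemma}

\begin{proof}
The longest step of such a walk has length in $(\ell/2,\ell]$ for some $\ell\in\{1,2,4,\dots\}$. Remove the first longest step, whose weight is at most $C\ell^{-d-\alpha}$. There remain a walk starting at $a$ and a walk ending at $b$, and these determine the original walk. Both have steps of length at most $\ell$, and one of them has diameter at least $(t-\ell)/2$. By Lemma \ref{l:trunc}(c), the weight in question is at most
$$
C\sum_{\ell\in\{1,2,4,\dots\}}\ell^{-d-\alpha}m(\ell)^2e^{-ct/\ell}.
$$
For $\ell\le t$ use $m(\ell)\le m(t)$ and $\sum_{\ell\le t}\ell^{-d-\alpha}e^{-ct/\ell}\le Ct^{-d-\alpha}$. For $\ell>t$ use $m(\ell)\le(\ell/t)^\alpha m(t)$ and $\sum_{\ell>t}\ell^{\alpha-d}\le Ct^{\alpha-d}$. Both sums are over dyadic $\ell$.
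\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
The claim is that $G(0,x)\asymp|x|^{-d-\alpha}m(|x|)^2$. The upper bound is Lemma \ref{l:diam} with $t=|x|$. For $|x|<3$ the lower bound follows from $G(0,x)\ge zJ(x)$. For $|x|\ge3$ let $r=|x|/3$. Joining a walk in $B_r$ that starts at $0$ to a walk in $B(x,r)$ that ends at $x$ gives $G(0,x)\ge c|x|^{-d-\alpha}\chi_r^2$. Now apply Lemma \ref{l:trunc}(a).
\end{proof}

Since $G(a,a)=1$, we have $G(a,v)\le C(1+|v-a|)^{\alpha-d}$ for all $a,v$. Splitting the sums below according to whether $|v-a|\le r$, we obtain
\begin{equation}\label{e:G}
\sum_{v\in B_r}G(a,v)\le Cr^\alpha,\qquad\sum_vj_r(v)G(v,a)\le Cr^{-d},\qquad a\in\Z^d,\ r\ge1 .
\end{equation}

\section{Uniform Boundary Harnack Principle}

In this section $D$ is an arbitrary subset of $\Z^d$ and $r\ge1$. The role of the tail integral is played by
$$
\Lambda_D(r,y)=\sum_vj_r(v)\,G_{D\setminus B_r}(v,y).
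$$
The walks counted here avoid $B_r$, so they can be joined to any walk inside $B_r$. By \eqref{e:jump},
\begin{equation}\label{e:lower}
G_D(x,y)\ge c_0\,\chi_{D\cap B_r}(x)\,\Lambda_D(r,y),\qquad x\in B_r,\ y\notin B_r .
\end{equation}
The next lemma shows that avoiding $B_r$ costs only a constant factor. It is our substitute for the Markov property.

\begin{lemma}\label{l:avoid}
If $y\notin B_{2r}$, then $\sum_vj_r(v)G_D(v,y)\le C\Lambda_D(r,y)$.
\end{lemma}

\begin{proof}
Let $s\in[r,2r]$. A walk from $v$ to $y$ either avoids $B_s$, or it has a last point $a$ in $B_s$, followed by a point $b\notin B_s$. Cutting there and averaging over $s$ by \eqref{e:avg}, we get
$$
G_D(v,y)\le G_{D\setminus B_r}(v,y)+\sum_{a\in B_{2r}}\sum_bG(v,a)J_r(b-a)G_{D\setminus B_r}(b,y).
$$
Multiply by $j_r(v)$. Sum first over $v$, using \eqref{e:G}, and then over $a$, using \eqref{e:sum2}.
\end{proof}

Next comes a Carleson-type estimate, which we prove by the standard device of a weighted maximum.

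\begin{lemma}\label{l:carl}
If $x\in B_{2r}$ and $y\notin B_{4r}$, then $G_D(x,y)\le Cr^\alpha\Lambda_D(r,y)$.
\end{lemma}

\begin{proof}
Write $u=G_D(\cdot,y)$, $\Lambda=\Lambda_D(r,y)$ and $\rho(v)=3r-|v|$. Let $v$ maximize $\rho^du$ on $B_{3r}$. Since $\rho\ge r$ on $B_{2r}$, it suffices to prove
\begin{equation}\label{e:max}
\rho(v)^du(v)\le Cr^{d+\alpha}\Lambda .
\end{equation}
If $a\in B_{3r}$, $1\le\ell\le r$ and $|b-a|\ge\ell$, then $r+|b|\le5(r/\ell)|b-a|$. So by Lemma \ref{l:avoid},
\begin{equation}\label{e:long}
\sum_{b:\,|b-a|\ge\ell}zJ(b-a)u(b)\le C(r/\ell)^{d+\alpha}\Lambda .
\end{equation}
Let $K=K(2^{-d-1})$ be as in Lemma \ref{l:trunc}(b). If $\rho(v)<4K$, we cut after the first step and obtain \eqref{e:max} from \eqref{e:long} with $a=v$ and $\ell=1$.

Otherwise let $\ell=\rho(v)/(4K)\in[1,r]$, and choose $s\le K\ell$ with $\varphi_\ell(s)\le2^{-d-1}$. Since $B(v,s)\subset B_{3r}$, every walk from $v$ to $y$ leaves $B(v,s)$. Thus
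$$
u(v)\le\sum_{a\in B(v,s)}\ \sum_{b\notin B(v,s)}G_{B(v,s)}(v,a)\,zJ(b-a)\,u(b).
$$
If $|b-a|\le\ell$, then $|b-v|\le\rho(v)/2$, and so $u(b)\le2^du(v)$ by the choice of $v$. These terms contribute at most $u(v)/2$. By \eqref{e:long} and Lemma \ref{l:box}, the other terms contribute at most
$$
C\chi_s(r/\ell)^{d+\alpha}\Lambda\le C\ell^{-d}r^{d+\alpha}\Lambda .
$$
As $u(v)<\infty$, this proves \eqref{e:max}.
\end{proof}

\begin{thm}\label{t:bhp}
For every $D\subset\Z^d$, $r\ge1$, $x\in B_{r/2}$ and $y\notin B_{4r}$,
$$
c_0\,\chi_{D\cap B_r}(x)\,\Lambda_D(r,y)\le G_D(x,y)\le C\,\chi_{D\cap B_r}(x)\,\Lambda_D(r,y).
$$
Consequently $G_D(x,y)G_D(x',y')\le C\,G_D(x,y')G_D(x',y)$ for all $x,x'\in B_{r/2}$ and $y,y'\notin B_{4r}$.
\end{thm}

\begin{proof}
The lower bound is \eqref{e:lower}. Cutting at the first exit from $B_s$ and averaging over $s\in[r/2,r]$, we get
\begin{equation}\label{e:exit}
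G_D(x,y)\le\sum_aG_{D\cap B_r}(x,a)\sum_bJ_r(b-a)G_D(b,y).
\end{equation}
Fix $a\in B_r$. By Lemma \ref{l:carl} and \eqref{e:sum1}, the points $b\in B_{2r}$ contribute at most $C\Lambda_D(r,y)$ to the inner sum. For $b\notin B_{2r}$ we have $J_r(b-a)\le Cj_r(b)$, and Lemma \ref{l:avoid} gives the same bound. It remains to sum over $a$.
\end{proof}

We also need to know that returns from far away are unlikely, again uniformly in $D$.

\begin{lemma}\label{l:return}
Let $x\in D\cap B_{r/2}$, $y\in D\setminus B_{2r}$ and $t\ge4$. Then
$$
\P^D_{x,y}\big(\omega\text{ leaves }B_{tr}\text{ before its last visit to }B_r\big)\le Ct^{\alpha-d}.
$$
\end{lemma}

\begin{proof}
For $a\in B_{2r}$ let $H(b,a)$ be the weight of the walks from $b$ to $a$ in $D$ that are not contained in $B_{tr}$. These have diameter at least $tr/2$, so $H(b,a)\le C(tr)^{\alpha-d}$ for every $b$ by Lemma \ref{l:diam}.

If a walk counted in $H(x,a)$ is cut at its first exit from $B_s$, $s\in[r/2,r]$, the second piece is not contained in $B_{tr}$. Hence \eqref{e:exit} holds with the function $H(\cdot,a)$ in place of $G_D(\cdot,y)$. By \eqref{e:sum1},
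$$
H(x,a)\le C\chi_{D\cap B_r}(x)\,r^{-d}\,t^{\alpha-d}.
$$
Now cut a walk in the event of the lemma at its last visit to $B_s$, and average over $s\in[r,2r]$. By \eqref{e:sum2}, the weight of the event is at most
$$
\sum_{a\in B_{2r}}\sum_bH(x,a)J_r(b-a)G_{D\setminus B_r}(b,y)\le Ct^{\alpha-d}\chi_{D\cap B_r}(x)\Lambda_D(r,y).
$$
Divide by $G_D(x,y)$ and use \eqref{e:lower}.
\end{proof}

\section{Crossings of Annuli and the Infinite Walk}

For $r\ge1$ and $R\ge4r$, define a measure on the walks $\zeta$ contained in $B_R\setminus B_r$ by
$$
\nu_{r,R}(\zeta)=(r/R)^\alpha\,j_r(\zeta_0)\,w(\zeta).
$$

\begin{lemma}\label{l:mass}
If $4\le4r\le R\le\xi$, then the total mass of $\nu_{r,R}$ lies between $c$ and $C$.
\end{lemma}

\begin{proof}
We must show that $M:=\sum_vj_r(v)\chi_{B_R\setminus B_r}(v)\asymp(R/r)^\alpha$. The upper bound follows from $M\le Cr^{-\alpha}\chi_{2R}$.

If $2r<|v|\le3r$, then $B(v,r)\subset B_R\setminus B_r$. Hence $M\ge cr^{-\alpha}\chi_r\ge c$. Now apply Theorem \ref{t:bhp} with $D=B_R$ and $x=0$, and sum over $y\notin B_{4r}$. Using \eqref{e:G} for the remaining $y$, and Lemma \ref{l:trunc}(a), we get
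$$
cR^\alpha\le\chi_R\le Cr^\alpha+C\chi_rM\le Cr^\alpha M . \qedhere
$$
\end{proof}

Fix radii $r_0,\dots,r_n$ with $r_0\ge1$ and $r_{i+1}\ge4r_i$. For $0\le i<n$ put $A_i=B_{r_{i+1}}\setminus B_{r_i}$ and $\nu_i=\nu_{r_i,r_{i+1}}$.

Given a walk, we \emph{mark} its steps independently. A step from $a\in B_{r_i}$ to $v\in A_i$ is marked with probability $c_0j_{r_i}(v)/(zJ(v-a))$, which is at most $1$ by \eqref{e:jump}. Steps not of this form are never marked. The weight of a walk together with its marks is again a product over the steps. A marked step contributes $c_0j_{r_i}(v)$, which does not depend on $a$.

We say that $\omega$ \emph{crosses $A_i$ along $\zeta$} if it is obtained by joining, in this order, a walk in $B_{r_i}$, the walk $\zeta$ in $A_i$, and a walk outside $B_{r_{i+1}}$, and if the first joining step is marked.

\begin{lemma}\label{l:cross}
Let $D\supset A_i$, $x\in D\cap B_{r_i/2}$ and $y\in D\setminus B_{4r_{i+1}}$. Then for every walk $\zeta$ in $A_i$,
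$$
\P^D_{x,y}(\omega\text{ crosses }A_i\text{ along }\zeta)\ge c\,\nu_i(\zeta).
$$
\end{lemma}

\begin{proof}
Write $r=r_i$ and $R=r_{i+1}$. By \eqref{e:jump}, the event has weight at least
$$
c_0^2\,\chi_{D\cap B_r}(x)\,j_r(\zeta_0)\,w(\zeta)\,\Lambda_D(R,y).
$$
Since $j_r\le Cj_R$ outside $B_R$, Lemmas \ref{l:avoid} and \ref{l:carl} at radius $R$ give
$$
\Lambda_D(r,y)\le Cr^{-\alpha}\max_{v\in B_R}G_D(v,y)+C\sum_vj_R(v)G_D(v,y)\le C(R/r)^\alpha\Lambda_D(R,y).
$$
The claim now follows from the upper bound in Theorem \ref{t:bhp}.
\end{proof}

Let $\sA_i$ be a set of pairs of walks in $A_i$. We call $i$ \emph{successful} for $(\omega,\omega')$ if $\omega$ and $\omega'$ cross $A_i$ along walks $\zeta$ and $\zeta'$ with $(\zeta,\zeta')\in\sA_i$.

\begin{prop}\label{p:many}
Let $\omega,\omega'$ be independent marked walks with laws $\P^D_{x,y}$ and $\P^{D'}_{x',y'}$, where $D,D'\supset B_{r_n}\setminus B_{r_0}$, $x,x'\in B_{r_0/2}$ and $y,y'\notin B_{4r_n}$. Suppose that $\lambda\in(0,1]$ and $\nu_i\otimes\nu_i(\sA_i)\ge\lambda$ for $0\le i<n$. Then the probability that no index is successful is at most $e^{-c\lambda n}$.
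\end{prop}

\begin{proof}
Extend the radii by $r_{i+1}=4r_i$ for $i\ge n$. We explore the walks in rounds, starting with $i_1=0$. If $i_k\ge n$, we stop. Otherwise, in round $k$ we reveal both walks, with their marks, up to their \emph{last} visits to $B_{r_{i_k+1}}$. We then let $i_{k+1}$ be the least $i\ge i_k+2$ such that both revealed parts lie in $B_{r_i}$. Let $\sF_k$ be generated by the first $k$ rounds, and let $S_k$ be the event that $i_k$ is successful. Both $S_k$ and $i_{k+1}$ are $\sF_k$-measurable.

Let $k\ge2$, consider an atom of $\sF_{k-1}$ on which $i_k<n$, and put $\rho=r_{i_{k-1}+1}$. The atom is the event that $\omega$ and $\omega'$ begin with two given marked walks $\eta$ and $\eta'$ and afterwards avoid $B_\rho$. Indeed, on this event the earlier rounds can be read off from $\eta$ and $\eta'$. Conditionally on the atom, the two remaining parts are therefore independent. The remaining part of $\omega$ has law $\P^{\widehat D}_{\widehat x,y}$, where $\widehat x$ is the last point of $\eta$ and
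$$
\widehat D=\{\widehat x\}\cup\big(D\setminus(\eta\cup B_\rho)\big).
$$
By the choice of $i_k$, we have $\widehat x\in B_{r_{i_k}/2}$, $\eta\subset B_{r_{i_k}}$ and $\widehat D\supset A_{i_k}$. In particular, if the remaining part crosses $A_{i_k}$ along $\zeta$, then so does $\omega$. The same statements hold for $\omega'$, and they hold for $k=1$ with $\widehat D=D$ and $\widehat x=x$.

Put $T_k=i_{k+1}-i_k$. Lemma \ref{l:cross}, and Lemma \ref{l:return} at radius $r_{i_k+1}$, show that on $\{i_k<n\}$,
$$
\P(S_k\mid\sF_{k-1})\ge c\lambda,\qquad\P(T_k>l+1\mid\sF_{k-1})\le C4^{-l(d-\alpha)},\quad l\ge1 .
$$
Hence, if $\beta$ is a sufficiently small constant multiple of $\lambda$,
$$
\E\big[e^{\beta T_k}\1_{S_k^c}\mid\sF_{k-1}\big]\le1+C\beta-c\lambda\le1 .
$$
So $e^{\beta i_{k+1}}\1_{S_1^c\cap\dots\cap S_k^c}$, stopped at the last round, is a supermartingale starting from $1$. There are at most $n$ rounds. If no index is successful, the final value is at least $e^{\beta n}$, and the claim follows from Markov's inequality.
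\end{proof}

\begin{proof}[Proof of Theorem \ref{t:inf}]
Fix $\eta$, an integer $r\ge1$ with $\eta\subset B_r$, and $n\ge1$. Take $r_i=4^ir$, and let $\sA_i$ consist of all pairs of walks in $A_i$. Suppose that
$$
\xi\ge r_n,\qquad D,D'\supset B_{r_n},\qquad y,y'\notin B_{4r_n},
$$
and let $\omega,\omega'$ be independent marked walks with laws $\P^D_{0,y}$ and $\P^{D'}_{0,y'}$. By Lemma \ref{l:mass} and Proposition \ref{p:many}, the event $S$ that some index is successful has probability at least $1-e^{-cn}$.

On $S$, let $i$ be the largest successful index. Exchange the initial pieces of $\omega$ and $\omega'$ that lie in $B_{r_i}$, together with their marks, and keep the two steps into $A_i$ marked. Neither walk returns to $B_{r_i}$, so the result is again a pair of self-avoiding walks, in $D$ and $D'$ respectively. The index $i$ is still successful, and the success of larger indices is unaffected. Thus the exchange is an involution of $S$. It preserves probabilities, because the weight of a marked step does not depend on its starting point. It also interchanges the events $\{\omega\in[\eta]\}$ and $\{\omega'\in[\eta]\}$. Therefore
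\begin{equation}\label{e:cauchy}
\big|\P^D_{0,y}([\eta])-\P^{D'}_{0,y'}([\eta])\big|\le e^{-cn}.
\end{equation}

Take $D'=B_{5r_n}$ and $y'=5r_ne_1$. Since $D'$ is finite, the second probability in \eqref{e:cauchy} is continuous in $z$. Also $\xi\to\infty$ as $z\to z_c$, by \eqref{e:mf}. So in the limit described in the theorem, the upper and lower limits of $\P^D_{0,y}([\eta])$ differ by at most $2e^{-cn}$. As $n$ is arbitrary, the limit exists. Call it $p(\eta)$.

On $S\cap\{\omega\in[\eta]\}$, the point of $\omega$ that follows $\eta$ lies in $B_{r_n}$. Writing $\eta v$ for $\eta$ extended by $v$, we get
$$
0\le p(\eta)-\sum_{v\in B_{r_n}\setminus\eta}p(\eta v)\le e^{-cn}.
$$
Hence $p(\eta)=\sum_{v\notin\eta}p(\eta v)$, and Kolmogorov's extension theorem gives a probability measure with $\P_\infty([\eta])=p(\eta)$.

Finally, $\P_z=\sum_y\chi^{-1}G(0,y)\,\P^{\Z^d}_{0,y}$. By \eqref{e:G}, the terms with $|y|\le R$ have total mass at most $CR^\alpha/\chi$, which tends to $0$ as $z\uparrow z_c$. So $\P_z([\eta])\to p(\eta)$.
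\end{proof}

\section{Susceptibility Estimates}

In this section $z<z_c$. Let $\pi(z)$ be the probability that two independent walks with law $\P_z$ meet only at $0$, and let $h(z)=z\chi(z)$. Up to translation, a walk with a distinguished point is the same as a pair of walks from $0$ that meet only at $0$. Therefore
\begin{equation}\label{e:ode}
h'(z)=\sum_n(n+1)z^nZ_n=\chi(z)^2\pi(z).
\end{equation}
Our main task is to show that $\pi$ is small when $d\le2\alpha$. The argument is that if walks rarely intersect, then they can be joined so freely that intersections do not become rarer at larger scales. For percolation, the principle that weak interaction cannot persist in low dimensions is used in \cite{H3}.

For $r\ge1$ let $U(r)$ be the sum of $w(\omega)w(\omega')$ over the pairs of intersecting walks such that $\omega_0=0$ and both diameters are at most $r/2$. Every such pair lies in $B_r$. Put
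$$
g(r)=r^{-d-2\alpha}U(r).
$$
Then $U$ is nondecreasing and $g(1)=1$. Let $\overline\nu_{r,R}$ be $\nu_{r,R}$ normalized to have mass one. Let $q(r,R)$ be the probability that two independent walks with law $\overline\nu_{r,R}$ intersect.

\begin{lemma}\label{l:flow}
Let $4\le4r\le R\le\xi$.
\begin{itemize}
\item[(a)] $q(r,4r)\ge c\,g(r)$.
\item[(b)] $q(r,R)\le C(R/r)^dg(4R)$.
\item[(c)] If $q(r,R)\le1/12$, then $g(4R)\ge c\,(R/r)^{2\alpha-d}g(r)$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{l:mass}, normalizing the measures changes only constants.

(a) Translate a pair counted in $U(r)$ by any $v$ with $2r<|v|\le3r$. This gives an intersecting pair in $B_{4r}\setminus B_r$. Hence $q(r,4r)\ge cr^{-2d-2\alpha}r^dU(r)$.

(b) Walks in $B_R$ have diameter at most $2R$. Sum $j_r$ over the starting point of the first walk, and bound $j_r$ by $r^{-d-\alpha}$ at the starting point of the second. This gives
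$$
q(r,R)\le C(r/R)^{2\alpha}\,r^{-\alpha}\,r^{-d-\alpha}\,U(4R)\le C(R/r)^dg(4R).
$$

(c) Four independent walks with law $\overline\nu_{r,R}$ are pairwise disjoint with probability at least $1-6q(r,R)\ge1/2$. By Lemma \ref{l:mass},
$$
\sum\ \prod_{k=1}^4j_r(\zeta^k_0)\,w(\zeta^k)\ge c\,(R/r)^{4\alpha},
$$
where the sum is over pairwise disjoint walks $\zeta^1,\dots,\zeta^4$ in $B_R\setminus B_r$.

Take such a quadruple and a pair $(\omega,\omega')$ counted in $U(r)$. Form $\widetilde\omega$ by joining the reversal of $\zeta^1$, then $\omega$, then $\zeta^2$. Form $\widetilde\omega'$ in the same way from $\zeta^3$, $\omega'$ and $\zeta^4$. These are intersecting self-avoiding walks in $B_R$. After the translation that moves $\widetilde\omega_0$ to $0$, they form a pair counted in $U(4R)$.

This construction is injective. Indeed, any common point $a$ of $\widetilde\omega$ and $\widetilde\omega'$ belongs to $\omega\cap\omega'\subset B_{r/2}$. So $\omega$ and $\omega'$ consist exactly of the points of $\widetilde\omega$ and $\widetilde\omega'$ within distance $r/2$ of $a$. This description is translation invariant, and $\omega_0=0$ then determines the translation. Applying \eqref{e:jump} to the four joining steps, we conclude that $U(4R)\ge c(R/r)^{4\alpha}U(r)$.
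\end{proof}

\begin{lemma}\label{l:below}
If $d<2\alpha$, then $g(r)\ge c$ for $1\le r\le\xi$.
\end{lemma}

\begin{proof}
Fix $K\ge4$ so large that the factor $cK^{2\alpha-d}$ from Lemma \ref{l:flow}(c) is at least $1$. Suppose that $Kr\le\xi$. If $q(r,Kr)\le1/12$, then $g(4Kr)\ge g(r)$. Otherwise $g(4Kr)\ge cK^{-d}$ by Lemma \ref{l:flow}(b). By induction, $g((4K)^k)\ge1\wedge cK^{-d}$ whenever $(4K)^k\le\xi$. The monotonicity of $U$ takes care of the other radii.
\end{proof}

\begin{lemma}\label{l:at}
Let $d=2\alpha$. There are $c_1\in(0,1)$ and $C_2>0$ with the following property. If $r\ge1$, $0<\lambda\le1\wedge g(r)$ and $re^{C_2/\lambda}\le\xi$, then some $R\in[4r,re^{C_2/\lambda}]$ satisfies $q(r,R)>1/12$ and $g(R)\ge c_1\lambda$.
\end{lemma}

\begin{proof}
Let $N\ge0$ be the largest integer such that $4^Nr\le\xi$ and $q(r,4^ir)\le1/12$ for all $1\le i\le N$. Then
\begin{equation}\label{e:gi}
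g(4^ir)\ge c_1\lambda,\qquad0\le i\le N+1 .
\end{equation}
For $i\le1$ this follows from the monotonicity of $U$, and for $i\ge2$ from Lemma \ref{l:flow}(c).

We claim that $N\le C/\lambda$. Put $L=4^Nr$, assume $N\ge1$, and let $\zeta$ have law $\overline\nu_{r,L}$. By Lemmas \ref{l:box} and \ref{l:mass} and by \eqref{e:G}, for $t\ge1$,
$$
\P(\zeta\text{ starts outside }B_t)\le C(r/t)^\alpha,\qquad\P(\zeta\text{ ends in }B_t)\le C(t/L)^\alpha .
$$
So there is a constant integer $k\ge1$ such that, if $N>2k$, then with probability at least $3/4$ the walk $\zeta$ starts in $B_{4^kr/2}$ and ends outside $B_{4^{N-k+1}r}$. Given its endpoints $x,y$, it has law $\P^{B_L\setminus B_r}_{x,y}$.

Apply Proposition \ref{p:many} to two independent copies of $\zeta$, with the radii $4^kr,4^{k+1}r,\dots,4^{N-k}r$ and with $\sA_i$ the set of intersecting pairs. By \eqref{e:gi} and Lemmas \ref{l:flow}(a) and \ref{l:mass}, these sets have measure at least $c\lambda$. Thus, if $N>2k$,
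$$
\frac1{12}\ge q(r,L)\ge\frac12\Big(1-e^{-c\lambda(N-2k)}\Big).
$$
This proves the claim.

For a suitable $C_2$ we therefore have $R:=4^{N+1}r\le re^{C_2/\lambda}\le\xi$. The maximality of $N$ gives $q(r,R)>1/12$, and \eqref{e:gi} gives $g(R)\ge c_1\lambda$.
\end{proof}

\begin{prop}\label{p:pi}
There is $\beta\in(0,1)$ such that $\pi(z)\le C\chi^{-\beta}$ if $d<2\alpha$, and $\pi(z)\le C(\log(2+\chi))^{-\beta}$ if $d=2\alpha$.
\end{prop}

\begin{proof}
Since $\pi\le1$, we may assume that $\xi$ is large. Suppose that we have radii
\begin{equation}\label{e:radii}
1=r_0<\dots<r_n\le\xi^{1/2},\qquad r_{i+1}\ge4r_i,\qquad q(r_i,r_{i+1})\ge c .
\end{equation}
By \eqref{e:G}, a walk with law $\P_z$ ends in $B_{4r_n}$ with probability at most $C\xi^{-\alpha/2}$. Condition two independent such walks on their endpoints, and apply Proposition \ref{p:many} with $\sA_i$ the set of intersecting pairs. If some index is successful, the walks meet away from $0$. Hence
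$$
\pi(z)\le C\xi^{-\alpha/2}+e^{-cn}.
$$

If $d<2\alpha$, then by Lemmas \ref{l:below} and \ref{l:flow}(a) the radii $r_i=4^i$ satisfy \eqref{e:radii} with $n\ge c\log\xi$.

If $d=2\alpha$, start from $r_0=1$ and obtain $r_{i+1}$ from Lemma \ref{l:at} with $r=r_i$ and $\lambda=c_1^i$. This produces $r_1,\dots,r_n$ satisfying \eqref{e:radii} as long as $C_2\sum_{i<n}c_1^{-i}\le\frac12\log\xi$. So we can take $n\ge c\log\log\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:chi}]
Note that $h\asymp\chi$, that $h\ge1/2$, and that $h(z)\to\infty$ as $z\uparrow z_c$.

For the upper bounds we use the classical bubble inequality; see \cite[Section 1.5]{MS}. Given two walks from $0$, cut both at the last point of the second walk that lies on the first. The two final pieces meet only at that point. Hence $\chi^2\le{\sf B}\,\chi^2\pi$, where ${\sf B}=\sum_xG(0,x)^2$. By Theorem \ref{t:two}, ${\sf B}$ is at most $C$, $C\log(2+\xi)$ and $C\xi^{2\alpha-1}$ in cases (i), (ii) and (iii) respectively. So by \eqref{e:ode}, $h'$ is at least
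$$
ch^2,\qquad ch^2/\log(2+h),\qquad ch^{1/\alpha}
$$
respectively. Integrating from $z$ to $z_c$, we find that $\eps$ is at most $C/h$, $C\log(2+h)/h$ and $Ch^{1-1/\alpha}$ respectively. These imply the three upper bounds on $\chi$.

The lower bound in (i) is \eqref{e:mf}. In case (ii), \eqref{e:ode} and Proposition \ref{p:pi} give $h'\le Ch^2(\log(2+h))^{-\beta}$. Integration gives $\eps\ge c(\log(2+h))^\beta/h$. Since $\log(2+h)\ge c|\log\eps|$ by \eqref{e:mf}, the lower bound follows. In case (iii) we get $h'\le Ch^{2-\beta}$, so $\eps\ge ch^{\beta-1}$ and $\chi\ge c\,\eps^{-1/(1-\beta)}$.

It remains to estimate $g_{\rm ren}$ in case (iii). By Lemma \ref{l:below}, $g_{\rm ren}(z)\ge g(\xi)\ge c$. For the upper bound, use \eqref{e:phi} to choose $s\le C\xi$ with $\varphi_\infty(s)\le1/2$. A walk with $k$ $s$-exits is covered by $k+1$ balls of radius $s$. If two walks have $k$ and $k'$ $s$-exits, then at most $C(k+1)(k'+1)\xi^d$ translates of the second meet the first. By \eqref{e:SL},
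$$
g_{\rm ren}(z)\le C\Big(\sum_{k\ge0}(k+1)2^{-k}\Big)^2\le C . \qedhere
$$
\end{proof}

\section{Remarks on {\bf (H)}}

Apart from the symmetry $J(x)=J(-x)$, only the two-sided bound in {\bf (H)} was used. The weights need not be monotone, smooth or invariant under lattice rotations.

The restriction $\alpha<1$ enters through \eqref{e:sum1}, which forces a walk to leave a large ball by a long step, and through its consequence $\alpha<d$. Lemma \ref{l:box} holds for all $\alpha>0$, but the later arguments do not extend to $\alpha\ge1$. We therefore prove nothing about the non-mean-field regimes in dimensions two and three.

Three questions remain open for $\alpha<1$. Theorem \ref{t:chi}(iii) shows that the lower and upper limits of $\log\chi/|\log\eps|$ lie in $(1,\alpha/(1-\alpha)]$, but not that they are equal. Theorem \ref{t:chi}(ii) does not identify the power of the logarithm, which is predicted to be $1/4$. Finally, the measures in Theorem \ref{t:inf} are on walks of variable length, and we have not shown that walks with exactly $n$ steps converge to $\P_\infty$.

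\end{document}
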